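# Syzygies of cohomological Hall algebras and the cohomology of moduli of simple objects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spaces of minimal generators, relations and higher syzygies of the semistable cohomological Hall algebra of an arbitrary quiver or curve. Together they form the exterior algebra on the homology of the stack of simple objects. We apply this in two directions. We obtain a closed formula for all Betti numbers of the moduli spaces of simple representations of a symmetric quiver, including the spaces of irreducible tuples of matrices. We also give explicit generators and relations for torsion sheaves on every weighted projective curve, and hence for regular representations of every acyclic extended Dynkin quiver.

## 1. Introduction

We work over $\mathbb C$ with rational coefficients, and $H_*$ always denotes Borel–Moore homology. Let $\mathcal A$ be one of the following categories:

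- **(Q)** semistable representations of fixed slope of a finite quiver, for any stability (the trivial stability gives all representations);
- **(B)** semistable bundles of fixed slope on a smooth projective curve;
- **(T)** torsion sheaves on a weighted projective curve.

Let $\mathfrak M=\coprod_\alpha\mathfrak M_\alpha$ be its stack of objects and $\mathcal H=\bigoplus_\alpha H_*(\mathfrak M_\alpha)$ its cohomological Hall algebra (CoHA) [KS]. The basic problem is to describe $\mathcal H$ by generators and relations. The minimal generators, relations and higher syzygies are the groups $\operatorname{Tor}_k^{\mathcal H}:=\operatorname{Tor}_k^{\mathcal H}(\mathbb Q,\mathbb Q)$ for $k=1,2,\dots$

### Previous results

For a symmetric quiver with trivial stability, $\mathcal H$ is free supercommutative after a sign twist (Efimov [Ef]). In case (Q) with symmetric Euler form, the same holds for an associated graded algebra (Davison–Meinhardt [DM]). In case (Q) in general, Franzen and Reineke [FR1] identified $\operatorname{Tor}_1^{\mathcal H}$ with the Chow groups of the stable locus.

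Further presentations were found case by case:

- for the Kronecker quiver, by Franzen–Reineke [FR2];
- for weighted projective lines with all weights equal to $2$, by Peerenboom [Pe];
- for torsion sheaves on unweighted curves, by Jindal–Lim [JL], using a shuffle description also found by Schiffmann–Vasserot.

On the geometric side, the moduli spaces of simple quiver representations were counted over finite fields by Reineke [Re] and Mozgovoy–Reineke [MR]. Their cohomology is usually not pure, so these counts do not determine the Betti numbers. For irreducible tuples of $d\times d$ matrices, the previous cohomological computations I know concern $d=2$ [NT, GW].

### The general theorems

Let $\mathfrak S^s$ be the stack of simple objects of $\mathcal A$ and $M^s$ its moduli space. In cases (Q) and (B) these are the stable objects. For a graded mixed Hodge structure $X=\bigoplus X_n$, put
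$$X^{(a)}=\bigoplus_n \operatorname{Gr}^W_{a-n}X_n .$$
For the homology of a smooth stack, this is Poincaré dual to $\bigoplus_i\operatorname{Gr}^W_{i+a}H^i$, so $X^{(0)}$ is the pure part. We write $\Lambda^\ell X\subset X^{\otimes \ell}$ for the antisymmetric tensors, with Koszul signs.

**Theorem A.** *Let $V=H_*(\mathfrak S^s)$. There are isomorphisms of Hodge structures, graded by numerical class,*
$$\operatorname{Tor}_k^{\mathcal H}\cong\bigoplus_{\ell=0}^k(\Lambda^\ell V)^{(k-\ell)} .$$
*In particular, the space of minimal generators is $V^{(0)}$, and the space of minimal relations is $\Lambda^2V^{(0)}\oplus V^{(1)}$.*

No symmetry of the Euler form $\chi$ is assumed. Theorem A categorifies the counting formula [MR, Theorem 4.1]. For wild categories it determines the space of relations, but does not give formulas for them. Its proof rests on the following theorem, which is fully explicit.

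Let $M\subset M^s$ be a smooth locally closed subvariety in each numerical class, and let $\mathfrak S$ be its preimage in $\mathfrak S^s$. Then $V=H_*(\mathfrak S)\cong H^*(M)[z]$. Let $\mathfrak M^\ell$ be the stack of objects of length $\ell$ whose composition factors lie in $M$. The Hall product makes
$$\mathcal G(M)=\bigoplus_\ell H_*(\mathfrak M^\ell)$$
an algebra graded by length. On $\mathfrak S\times\mathfrak S$, with universal objects $S_1,S_2$, put
$$r=-\chi(S_2,S_1),\qquad c_i=c_i\big(-R\mathrm{Hom}(S_2,S_1)\big),\qquad u=z_1-z_2,\qquad \zeta=c_r+\frac{c_{r+1}}{u}.$$

**Theorem B.** *We have $\zeta\Lambda^2V\subset V\otimes V$ and*
$$\mathcal G(M)=T(V)/(\zeta\Lambda^2V).$$
*This algebra is Koszul, that is, $\operatorname{Tor}_\ell$ is concentrated in length $\ell$. Moreover*
$$\operatorname{Tor}^{\mathcal G(M)}_\ell=\Big(\prod_{a<b}\zeta_{ab}\Big)\Lambda^\ell V\subset V^{\otimes\ell}.$$

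This covers the CoHA of nilpotent representations of every quiver. For symmetric quivers the resulting quadratic algebras are, up to signs, those studied algebraically in [DFR, DFKR]. For torsion sheaves on an unweighted curve, Theorem B recovers the presentation of [JL].

### Betti numbers

Let $Q$ be a symmetric quiver and $M_d$ the moduli space of its simple representations of dimension vector $d$. Put
$$m_d(q,s)=\sum_{i,a}\dim \operatorname{Gr}^W_{2i}H_c^{2i+a}(M_d)\,q^i(-s)^a .$$
Let $\tau$ be the linear operator $x^d\mapsto(-q^{1/2})^{-\chi(d,d)}x^d$, and let
$$A=\tau\sum_d\frac{x^d}{\prod_{i}\prod_{j=1}^{d_i}(1-q^{-j})}.$$
We use the plethystic $\operatorname{Exp}$ and $\operatorname{Log}$ on $\mathbb Q[s]((q^{-1/2}))[[x]]$. The $n$-th Adams operation raises $q^{1/2}$, $s$ and the $x_i$ to the $n$-th power.

**Theorem C.** *The cohomology of $M_d$ is of Hodge–Tate type, and*
$$\operatorname{Exp}\Big(\frac{s}{1-q}\sum_{d\ne0}m_d(q,s)\,x^d\Big)=\tau\operatorname{Exp}(-s\operatorname{Log}A).$$
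*The compactly supported Poincaré polynomial of $M_d$ is $m_d(t^2,-t)$.*

The known point count is the specialization $s=1$.

### Weighted projective curves

Let $X$ be a connected smooth projective curve $C$ with a finite set $P$ of marked points of weights $w_p\ge2$. Let $\omega\in H^2(C)$ be the point class, $\Delta\in H^2(C\times C)$ the diagonal class, and $\varepsilon:H^*(C)\to\mathbb Q$ the projection to degree $0$.

Take generators $g(f)$, linear in $f\in H^*(C)[z]$, and generators $e_\nu(f)$, linear in $f\in\mathbb Q[z]$. Here $\nu=(p,j)$ with $p\in P$ and $j\in\mathbb Z/w_p$. A word followed by $[\varphi]$ is evaluated multilinearly, with one variable attached to each letter. For example, $e_\nu e_{\nu'}[x^ky^m]=e_\nu(z^k)e_{\nu'}(z^m)$.

Put $a(\nu,\nu')=1$ if $\nu=(p,j)$ and $\nu'=(p,j+1)$, and $a(\nu,\nu')=0$ otherwise. Put
$$\Pi_{p,j}=e_{p,j}\,e_{p,j-1}\cdots e_{p,j-w_p+1},$$
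with the variable $y_i$ attached to $e_{p,i}$.

**Theorem D.** *The CoHA of torsion sheaves on $X$ has these generators and the following defining relations.*

**(R1)** *The $e_\nu(f)$ with fixed $\nu$ anticommute. For $\nu\ne\nu'$, with $x$ attached to $e_\nu$ and $y$ to $e_{\nu'}$, and for all $\varphi\in\mathbb Q[x,y]$,*
$$e_\nu e_{\nu'}\big[(x-y)^{a(\nu',\nu)}\varphi\big]=e_{\nu'}e_\nu\big[(y-x)^{a(\nu,\nu')}\varphi\big].$$

**(R2)** *For all $f\in\Lambda^2(H^*(C)[z])$,*
$$gg\Big[\Big(1+\frac{\Delta}{z_1-z_2}\Big)f\Big]=0.$$

**(R3)** *For all $p\in P$ and $k\ge0$,*
$$\sum_j\Pi_{p,j}[y_0^k]=g(\omega z^k).$$

**(R4)** *With $y$ attached to the last letter and $\partial_j\varphi=(\varphi-\varphi|_{y\leftrightarrow y_j})/(y-y_j)$, for all $\gamma\in H^*(C)$,*
$$\big[g(\gamma z^k),e_{p,j}(z^m)\big]=\varepsilon(\gamma)\,(\Pi_{p,j-1}+\Pi_{p,j})\,e_{p,j}\big[\partial_j(y_0^ky^m)\big].$$

Proposition 7.2 gives a PBW basis. For $C=\mathbb P^1$ and all $w_p=2$, the elements $e_{p,1}(z^k)$, $e_{p,0}(z^k)$, $g(z^k)$, $g(\omega z^k)$ are the generators $e,f,g,h$ of [Pe].

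A tilting bundle identifies the regular representations of an acyclic extended Dynkin quiver with the torsion sheaves on a weighted projective line [GL], and it does so in families. So Theorem D presents all these CoHAs. The weights are $(a,b)$ for $\widetilde A_{a,b}$ (omitting weights $1$), $(2,2,n-2)$ for $\widetilde D_n$, and $(2,3,n-3)$ for $\widetilde E_n$.

## 2. Conventions

We use the following standard properties of the three kinds of categories; see [KS, Me].

1. Objects have finite length, and $\operatorname{Ext}^{\ge2}$ vanishes. Each class $\alpha$ has finitely many decompositions into classes of nonzero objects. The stack $\mathfrak M_\alpha$ is smooth, and is the quotient of a quasi-projective variety by a linearized action of a product of general linear groups. The complex $R\mathrm{Hom}$ between two families is represented by a two-term complex of vector bundles.

2. Let $\mathrm{Fl}_{\alpha_1,\dots,\alpha_k}$ be the stack of filtered objects with factors of classes $\alpha_i$, with the subobject listed first. It is projective over $\mathfrak M_{\sum\alpha_i}$. It is an iterated vector bundle stack over $\prod\mathfrak M_{\alpha_i}$, of relative dimension $-\sum_{a<b}\chi(\alpha_b,\alpha_a)$.

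3. The stack $\mathfrak S^s_\alpha$ is open in $\mathfrak M_\alpha$. It is a $\mathbb G_m$-gerbe over a smooth quasi-projective variety of dimension $1-\chi(\alpha,\alpha)$, and carries a line bundle of some weight $n\ne0$. We set $z=c_1/n$. Tensoring a family with a line bundle $L$ adds $c_1(L)$ to $z$.

Homology and direct images on quotient stacks are computed, in any finite range of degrees, on the usual quasi-projective approximations. On smooth stacks we identify homology with cohomology.

We identify
$$\mathcal H_{\alpha_1}\otimes\dots\otimes\mathcal H_{\alpha_k}=H_*(\mathrm{Fl}_{\alpha_1,\dots,\alpha_k}),\tag{1}$$
and give the left side the degree and Hodge structure of the right side. Multiplication is then pushforward. This fixes the internal grading and the Hodge structure on the bar complex and on $\operatorname{Tor}$.

The objects of length at least $\ell$ form a closed set, namely the image of the $\ell$-step flags. Over the locus of length exactly $\ell$, these flags are the composition series, and the forgetful map is proper and surjective. Hence $\mathfrak M^\ell$ is locally closed, and the Jordan–Hölder map
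$$J:\mathfrak M^\ell\to\operatorname{Sym}^\ell M$$
is continuous.

In a family of short exact sequences whose middle terms have constant length, the outer terms have locally constant length, by semicontinuity. So the Hall product on $\mathcal G(M)$ is well defined, and (1) has an analogue for it.

## 3. Finitely many simple objects

In this section we prove Theorem B for $M=\{S_1,\dots,S_n\}$. Here $\zeta=u^r$. The argument turns the socle count of Gösmann–Reineke [GR] into a free resolution.

Write $N=\mathcal G(M)=\bigoplus_{d\in\mathbb N^n}H_*(\mathfrak N_d)$, where $d$ records the composition multiplicities.

**Step 1: a complex.** Fix $d$. For $e\le d$, let $Y_e$ be the stack of pairs $U\subset E$ with $E\in\mathfrak N_d$ and $U\cong\bigoplus S_i^{e_i}$. It is proper over $\mathfrak N_d$, and it is a vector bundle stack over $B\mathrm{GL}_e\times\mathfrak N_{d-e}$. Thus
$$H_*(Y_e)=K_e\otimes N_{d-e},\qquad K_e:=H^*(B\mathrm{GL}_e).$$

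Let $Y_{e,i}$ parametrize chains $U'\subset U\subset E$ with $U/U'\cong S_i$. Forgetting $U'$ is a projective bundle $a_i:Y_{e,i}\to Y_e$. Forgetting $U$ is a proper map $b_i:Y_{e,i}\to Y_{e-\epsilon_i}$. Set
$$\partial=\sum_i(-1)^{e_1+\dots+e_{i-1}}\,b_{i*}a_i^* .$$

We have $\partial^2=0$ by base change. Removing two different simples in the two possible orders gives the same correspondence with opposite signs. Removing the same simple twice factors through pullback followed by pushforward along a $\mathbb P^1$-bundle, which is zero.

The same complex is defined over every locally closed part of $\mathfrak N_d$. It is compatible with closed pushforward and open restriction.

Now $Y_{e,i}$ lies in the stack of chains for which we only require that $U'$ is semisimple and $U/U'\cong S_i$. There it is cut out by the tautological section of the bundle $\operatorname{Ext}^1(U/U',U')$. Therefore $\partial$ is right $N$-linear, and is induced by the maps
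$$K_e\to K_{e-\epsilon_i}\otimes V,\qquad c\mapsto(-1)^{e_1+\dots+e_{i-1}}\operatorname{Eu}\big(\operatorname{Ext}^1(U/U',U')\big)\cdot c\big|_{B\mathrm{GL}_{e-\epsilon_i}\times B\mathbb G_m}.\tag{2}$$

We claim that the complex is exact for $d\ne0$.

**Step 2: exactness on fibres.** The fibre of $Y_e$ over $E$ is $\prod_i\operatorname{Gr}(e_i,\operatorname{Hom}(S_i,E))$. So the complex of the fibre is a tensor product of complexes $\bigoplus_eH_*(\operatorname{Gr}(e,m))$, at least one of which has $m>0$.

The Schubert classes $\Omega_I$, for $I=\{i_1<\dots<i_e\}\subset\{1,\dots,m\}$, have dimension $\sum_a(i_a-a)$. The hyperplanes in members of $\Omega_I$ sweep out $\Omega_{I\setminus i_1}$. This map is generically finite exactly when $i_1=1$, and it is then birational. So $\partial\Omega_I=\Omega_{I\setminus 1}$ if $1\in I$, and $\partial\Omega_I=0$ otherwise. This complex is exact for $m>0$.

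**Step 3: exactness on strata.** Stratify $\mathfrak N_d$ by the multiplicities in the layers of the socle series (compare [BSV, Lemma 2.6]). Having a subobject with given multiplicities and Loewy length at most $k$ is a closed condition. So the strata can be ordered with closed initial unions.

We replace each stratum $Z$ by the stack of objects equipped with their socle series of the given type. This is a proper bijection, so it does not change homology.

We show that $Z$ is smooth with even cohomology, by induction on the number of layers. With one layer it is $B\mathrm{GL}_d$. In general, $E$ is an extension of its last layer $\bigoplus S_i\otimes W_i$ by the preceding term $E'$ of the series. Let $L$ be the last layer of $E'$. The filtration is the socle series of $E$ exactly when all the composites
$$W_i\to\operatorname{Ext}^1(S_i,E')\to\operatorname{Ext}^1(S_i,L)$$
are injective.

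Over the stratum of $E'$, both Ext groups form vector bundles, since the corresponding Hom spaces have constant dimension. The second arrow is surjective because $\operatorname{Ext}^2=0$. So $Z$ is obtained from the stratum of $E'$ by Grassmann bundles, an affine bundle and a gerbe for a vector group. This completes the induction.

Each $Y_e|_Z$ is a product of Grassmann bundles over $Z$. The complex over $Z$ therefore consists of finitely generated free graded $H^*(Z)$-modules, and its reduction modulo $H^{>0}(Z)$ is the complex of a fibre. It is exact by Step 2 and the graded Nakayama lemma.

All these groups are even. So the long exact sequences of the stratification become short exact sequences of complexes, and the claim follows.

**Step 4: conclusion.** We have shown that $\bigoplus_eK_e\otimes N$ is a linear free resolution of $\mathbb Q$. Hence $N$ is quadratic and Koszul, and $\operatorname{Tor}_\ell^N\subset V^{\otimes\ell}$ is the image of $\bigoplus_{|e|=\ell}K_e$ under the iterated maps (2).

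On the word $(i_1,\dots,i_\ell)$, the image of $c$ is
$$(-1)^{\#\{a<b\,:\,i_a<i_b\}}\;c\prod_{a<b}(z_a-z_b)^{\dim\operatorname{Ext}^1(S_{i_b},S_{i_a})}.$$
The exponent is $r_{ab}+\delta_{i_ai_b}$. An antisymmetric polynomial is the Vandermonde determinant times a symmetric one. So the image is $\prod_{a<b}u_{ab}^{r_{ab}}\cdot\Lambda^\ell V$, where $u_{ab}=z_a-z_b$. The case $\ell=2$ gives the relations. ∎

## 4. Proof of Theorem B

### 4.1. The relations hold

We use a standard formula [Fu, Chapter 14]. Let $A\to B$ be a map of vector bundles on a smooth stack. The locus $Z\subset\mathbb P(A)$ of lines in the kernel is the zero locus of a section of $B(1)$. Let $[Z]^{\rm vir}$ be its localized Euler class, and let $\xi=c_1(\mathcal O(1))$. Then pushforward to the base sends
$$\xi^k\cap[Z]^{\rm vir}\longmapsto c_{\operatorname{rk}B-\operatorname{rk}A+1+k}(B-A).\tag{3}$$

Apply this first to $R\mathrm{Hom}(S_2,S_1)$ on $\mathfrak S\times\mathfrak S$. By Schur's lemma, $S_2(-1)\cong S_1$ on $Z$. So $Z$ lies over the diagonal of $M\times M$, and $\xi=-u$ on $Z$. It follows that
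$$c_{r+1+k}=(-u)^kc_{r+1},\qquad c_{r+1}\,f(z_1,z_1)=0\quad\text{for }f\in\Lambda^2V.\tag{4}$$
The second identity holds because $f(z_1,z_1)$ restricts to zero on the diagonal. It shows that $u$ divides $c_{r+1}f$, so $\zeta f\in V\otimes V$.

**Lemma 4.1.** *Multiplication $V\otimes V\to\mathcal G(M)$ kills $\zeta\Lambda^2V$.*

*Proof.* First take $M=M^s$. Let $\mathrm{Fl}$ be the stack of extensions $0\to S_1\to E\to S_2\to0$ of simple objects. The extension class defines a triangle
$$R\mathrm{Hom}(S_2,S_1)\to\mathcal K\to\mathcal O .$$
After any base change, $H^0(\mathcal K)=\operatorname{Hom}(S_2,E)$. Apply (3) to $\mathcal K$. The locus $Z$ has expected dimension $\dim\mathrm{Fl}-r$, and $\xi^k\cap[Z]^{\rm vir}$ pushes forward to $c_{r+k}$.

The points of $Z$ are triples $(E,U_1,U_2)$, where $U_1=S_1$ and $U_2=S_2(-1)$ are simple subobjects of $E$ with $U_2\cong E/U_1$. By the Jordan–Hölder theorem this condition is symmetric in $U_1$ and $U_2$. Let $\sigma$ be the involution exchanging them.

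The open part $U_1\ne U_2$ is the stack of split extensions with a chosen splitting. It is $\mathfrak S\times\mathfrak S$, which is smooth of the expected dimension. The complement is the part of $\mathrm{Fl}$ over the diagonal of $M\times M$. This has codimension $\dim M=r+1$ in $\mathrm{Fl}$, so its dimension is smaller than expected. Hence $[Z]^{\rm vir}$ is the fundamental class of the closure of the open part, and it is $\sigma$-invariant.

For general $M$, take the Gysin pullback of this class along $M\times M\subset M^s\times M^s$. This preserves both the $\sigma$-invariance and the pushforward formula.

Now let $f\in\Lambda^2V$. The class $f(U_1,U_2)\cap[Z]^{\rm vir}$ is anti-invariant under $\sigma$, so its pushforward to $\mathfrak M^2$ vanishes. On the other hand, $f(U_1,U_2)=f(z_1,z_2-\xi)$. By (4), its pushforward to $\mathrm{Fl}$ is
$$c_rf+c_{r+1}\frac{f(z_1,z_2)-f(z_1,z_1)}{u}=\zeta f.\qquad∎$$

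### 4.2. The size of the algebra

Note that $r\ge-1$. Equality holds only on a component of $M\times M$ consisting of a single pair $(S,S)$ with $S$ rigid. So the operators
$$D_k=u_{k,k+1}^{r_{k,k+1}}(1-\sigma_k),\qquad D=\prod_{a<b}u_{ab}^{r_{ab}}\sum_{\sigma\in \Sigma_\ell}\operatorname{sgn}(\sigma)\,\sigma$$
are well defined on $V^{\otimes\ell}$, where $\Sigma_\ell$ is the symmetric group and $\sigma_k=(k,k+1)$. Put
$$\mathcal P_0=T(V)/(u^r\Lambda^2V).$$
Its component of length $\ell$ is $V^{\otimes\ell}/\sum_k\operatorname{im}D_k$.

**Lemma 4.2.** *The algebra $\mathcal G(M)$ is generated by $V$ and has the same graded dimension as $\mathcal P_0$. The algebra $\mathcal P_0$ is Koszul, with $\operatorname{Tor}_\ell^{\mathcal P_0}=\operatorname{im}D\cong\Lambda^\ell V$.*

*Proof.* Work over one connected component of $\operatorname{Sym}^\ell M$. It has the form $Y/\Gamma$, where $Y$ is a component of $M^\ell$ and $\Gamma$ is a finite group acting faithfully. Let $\rho:M^\ell\to\operatorname{Sym}^\ell M$ be the quotient map.

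As $Y$ is a connected complex manifold, $\operatorname{End}(\rho_*\mathbb Q_Y)=\mathbb Q[\Gamma]$. So the direct summands of finite sums of copies of $\rho_*\mathbb Q_Y$ form a semisimple category $\mathcal S$. Every additive functor on $\mathcal S$ is exact.

Let $\widetilde J$ be the map from the stack of composition series to $\operatorname{Sym}^\ell M$. Consider the graded sheaves
$$\mathcal E=R^*J_!\mathbb Q,\qquad\mathcal F=R^*\widetilde J_!\mathbb Q .$$
By properties 2 and 3 of §2,
$$\mathcal F=\rho_*\big(\mathbb Q_{M^\ell}\otimes\mathbb Q[z_1,\dots,z_\ell]^\vee\big),$$
with degree shifts depending on the component. Each graded piece lies in $\mathcal S$.

The formulas for $D_k$ and $D$ define transposed endomorphisms $D_k^\vee$ and $D^\vee$ of $\mathcal F$. The dual of $H_c^*(\mathcal F)$ is $V^{\otimes\ell}$ with its operators $D_k,D$. The dual of the stalk of $\mathcal F$ at $\sum d_i[S_i]$ is the degree $d$ part of the same object for the finite set $\{S_i\}$.

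On stalks, the pullback $\mathcal E\to\mathcal F$ is the transpose of $\ell$-fold multiplication in $\mathcal G(\{S_i\})$. By §3, the sequence
$$0\to\mathcal E\to\mathcal F\xrightarrow{(D_k^\vee)}\mathcal F^{\oplus(\ell-1)}$$
is exact. So $\mathcal E$ is a direct summand of $\mathcal F$, and $H_c^*(\mathcal E)$ is dual to $(\mathcal P_0)_\ell$.

The compactly supported Leray spectral sequence of $\widetilde J$ degenerates at $E_2$, because its abutment is also dual to $V^{\otimes\ell}$. The $E_2$-page for $J$ injects into it. Hence the spectral sequence for $J$ degenerates too, and the map on abutments is injective. Dualizing proves the first assertion.

The length $\ell$ part of the bar complex of $\mathcal P_0$ has terms $V^{\otimes\ell}/\sum_{k\in I}\operatorname{im}D_k$, for $I\subset\{1,\dots,\ell-1\}$. Form the dual complex in $\mathcal S$, with terms $\bigcap_{k\in I}\ker D_k^\vee$. By §3, its stalks have cohomology only in bar degree $\ell$, and there the cohomology is the stalk of $\mathcal F/\ker D^\vee$. So the same holds for the complex of sheaves. Applying the exact functor $H_c^*(-)^\vee$ proves the second assertion. ∎

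### 4.3. Conclusion

Let $\mathcal P=T(V)/(\zeta\Lambda^2V)$. By Lemmas 4.1 and 4.2, $\mathcal P$ surjects onto $\mathcal G(M)$.

Filter $V^{\otimes\ell}$ decreasingly by the degree in $H^*(M^\ell)$. The leading term of $\zeta$ is $u^r$, so $\operatorname{gr}\mathcal P$ is a quotient of $\mathcal P_0$. Comparing graded dimensions gives
$$\mathcal P=\mathcal G(M),\qquad\operatorname{gr}\mathcal P=\mathcal P_0.\tag{5}$$
The spectral sequence of the filtered bar complex now shows that $\mathcal P$ is Koszul. It also shows that
$$\operatorname{Tor}^{\mathcal P}_\ell=\bigcap_kV^{\otimes(k-1)}\otimes\zeta\Lambda^2V\otimes V^{\otimes(\ell-k-1)}$$
has the graded dimension of $\Lambda^\ell V$.

Let $f\in\Lambda^\ell V$. By (4), each $\zeta_{ab}f$ is a polynomial in the $z_i$. So $f$ times any product of distinct factors $\zeta_{ab}$ with $a<b$ has no pole along any hyperplane $z_a=z_b$, and is a polynomial.

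The product of all the factors except $\zeta_{k,k+1}$ is $\sigma_k$-invariant. Therefore $\prod_{a<b}\zeta_{ab}\cdot f$ lies in the intersection above. Multiplication by $\prod\zeta_{ab}$ is injective, as one sees from its leading term. By dimension, its image is $\operatorname{Tor}_\ell^{\mathcal P}$. This proves Theorem B. ∎

The class $\prod\zeta_{ab}$ is a quotient of algebraic classes. Its complex degree $\sum r_{ab}$ equals the relative dimension of the flag stack over $\mathfrak S^\ell$. Hence, with convention (1), the isomorphism
$$H_*(\mathfrak S^\ell)\supset\Lambda^\ell V\xrightarrow{\ \sim\ }\operatorname{Tor}_\ell^{\mathcal G(M)}\tag{6}$$
preserves degrees and mixed Hodge structures.

## 5. Proof of Theorem A

In all three cases, $H_n(\mathfrak M_\alpha)$ is pure of weight $-n$. For (Q), the cycle map is an isomorphism [FR1, Theorem 5.1]. For (B), the cohomology is generated by tautological classes [AB]. For (T), see Proposition 7.2, whose proof does not use Theorem A.

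The main point is that the spectral sequence of the length filtration degenerates. This follows from the next lemma.

**Lemma 5.1.** *Let $L$ be a homological double complex with finitely many columns, indexed by $k$. Let $F^\ell L$ be a finite decreasing filtration by double subcomplexes. Suppose that the $E^2$-page of $\operatorname{gr}^\ell L$, taking vertical homology first, is concentrated in column $k=\ell$. Then $H(F^\ell L)\to H(\operatorname{gr}^\ell L)$ is surjective for all $\ell$.*

*Proof.* The hypothesis has two consequences for $\operatorname{gr}^jL$.

(a) Every homology class has a representative in columns $\le j$.

(b) Every cycle in columns $\le j-1$ is the boundary of a chain in columns $\le j$. Indeed, if the top column of the cycle is $k<j$, its top component defines zero in $E^2_k$. Subtracting the boundary of a chain in columns $k$ and $k+1$ removes that component, and we repeat.

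Given a class in $H(\operatorname{gr}^\ell L)$, use (a) to represent it by $c\in F^\ell L$ in columns $\le\ell$, with $\partial c\in F^{\ell+1}L$.

Suppose that $c$ lies in columns $\le j$ and $\partial c\in F^{j+1}L$, for some $j\ge\ell$. By (b) for $\operatorname{gr}^{j+1}L$, there is $b\in F^{j+1}L$ in columns $\le j+1$ with $\partial(c-b)\in F^{j+2}L$. Replace $c$ by $c-b$. After finitely many steps, $c$ is a cycle. ∎

Fix $\alpha\ne0$. Let $\mathrm{Fl}_k$ be the stack of flags $0=E_0\subsetneq\dots\subsetneq E_k=E$ with $E$ of class $\alpha$. Forgetting intermediate terms makes these stacks a finite semisimplicial object with proper face maps, augmented to $\mathrm{Fl}_1=\mathfrak M_\alpha$.

Pass to a quasi-projective approximation of $\mathfrak M_\alpha$. Let $L$ be the double complex whose $k$-th column consists of the locally finite chains on $\mathrm{Fl}_k$. Let $F^\ell L$ consist of the chains lying over the closed locus of objects of length $\ge\ell$.

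The total homologies of $L$, $F^\ell L$ and $\operatorname{gr}^\ell L$ are dual to the compactly supported cohomology of diagrams of varieties with proper maps. They carry mixed Hodge structures, compatible with the column spectral sequences and with the long exact sequences of closed pairs [De, §8; PS, Chapter 5]. We compute $H(L)$ in two ways.

*First computation.* By (1), the $E^1$-page of $L$ is the reduced bar complex of $\mathcal H$ in class $\alpha$. So $E^2_{k,n}=(\operatorname{Tor}_k^{\mathcal H})_{\alpha,n}$, which is pure of weight $-n$. The higher differentials change $n$, so they vanish. Hence
$$\operatorname{Gr}^W_{-n}H_{n+k}(L)=(\operatorname{Tor}_k^{\mathcal H})_{\alpha,n}.\tag{7}$$

*Second computation.* The $E^1$-page of $\operatorname{gr}^\ell L$ is the bar complex of $\mathcal G(M^s)$ in class $\alpha$ and length $\ell$. By Theorem B, its $E^2$-page is concentrated in column $\ell$. By (6),
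$$H_m(\operatorname{gr}^\ell L)\cong(\Lambda^\ell V)_{\alpha,m-\ell}.$$
By Lemma 5.1, the long exact sequences of the filtration break into short exact sequences. So $H_m(L)$ is an iterated extension of these mixed Hodge structures.

Combining this with (7), and using that polarizable pure Hodge structures are semisimple, we get
$$(\operatorname{Tor}_k^{\mathcal H})_{\alpha,n}\cong\bigoplus_\ell\operatorname{Gr}^W_{-n}(\Lambda^\ell V)_{\alpha,\,n+k-\ell}.$$
This is Theorem A. ∎

## 6. Proof of Theorem C

Let $\mathcal A$ be the category of all representations of the symmetric quiver $Q$. Then $\mathcal H_d=H^*(B\mathrm{GL}_d)$, so $\operatorname{Tor}^{\mathcal H}$ is of Tate type. By Theorem A, $\operatorname{Gr}^WV$ is a direct summand of $\operatorname{Tor}^{\mathcal H}$. This proves the Hodge–Tate assertion.

Record a class of dimension vector $d$ and weight $-2i$ by the monomial $q^ix^d$. Let
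$$\Theta=\sum_k(-s)^k[\operatorname{Tor}_k^{\mathcal H}].$$
We compute $\Theta$ in two ways.

The homology of $B\mathbb G_m$ has series $1/(q-1)$, so
$$\sum_a(-s)^a[V^{(a)}]=\frac1{q-1}\sum_d m_d(q,s)\,x^d .$$
All weights are even, so $V^{(a)}$ has parity $a$. Theorem A therefore gives
$$\Theta=\operatorname{Exp}\Big(\frac{s}{1-q}\sum_dm_d(q,s)\,x^d\Big).$$

Now regrade $H_n(\mathfrak M_d)$ to have degree $n+\chi(d,d)$. As $\chi$ is symmetric, the product respects this grading. On series, with odd classes counted negatively, the regrading is $\tau^{-1}$. The resulting series of $\mathcal H$ is $A$.

Efimov's theorem [Ef] states that, after twisting the product by a sign bicharacter, $\mathcal H$ is the free supercommutative algebra on a graded space $W$. The signed series of $W$ is then $\operatorname{Log}A$. The twist does not change the bar complex up to isomorphism.

An even generator with monomial $\mu$ contributes the factor $1-s\mu$ to $\tau^{-1}\Theta$. An odd generator with signed monomial $-\mu$ contributes $(1-s\mu)^{-1}$. Hence $\tau^{-1}\Theta=\operatorname{Exp}(-s\operatorname{Log}A)$, and Theorem C follows. ∎

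**Examples.** For the quiver with one vertex and $m$ loops, $M_d$ is the space of $m$-tuples generating the $d\times d$ matrix algebra, up to conjugation. Expanding the formula and applying Poincaré duality gives the following.

| $(m,d)$ | $\sum_i\dim H^i(M_d)\,t^i$ |
|---|---|
| $(m,2)$, $m\ge2$ | $\sum_{0\le i\le (m-2)/2}\big(t^{4i}+t^{4m-7-4i}\big)$ |
| $(2,3)$ | $1+t^3+t^4+t^5$ |
| $(2,4)$ | $1+t^4+t^5+t^7+t^8+3t^9+t^{10}+2t^{12}+2t^{13}+t^{14}$ |

For $(m,d)=(2,3)$ the point count is $q^{10}-q^8$. The groups $H^4$ and $H^5$ both have weight $6$, and they cancel in it.

## 7. Proof of Theorem D

### 7.1. Torsion sheaves

We use the parabolic description of torsion sheaves on $X$. An object $E$ consists of a torsion sheaf $F$ on $C$ and, for each $p\in P$, a periodic sequence
$$\cdots\to F_{p,j}\to F_{p,j+1}\to\cdots,\qquad F_{p,0}=F,\qquad F_{p,j+w_p}=F_{p,j}(p).$$
Every composite of $w_p$ consecutive maps is the canonical map. When $p$ is fixed, we drop it from the notation.

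The objects supported at $p$ are the nilpotent representations of the cyclic quiver with arrows $j\to j+1$. They are direct sums of uniserial objects. Their simples $S_\nu=S_{p,j}$ satisfy $\dim\operatorname{Ext}^1(S_\nu,S_{\nu'})=a(\nu,\nu')$.

The other simples are the $\mathcal O_x$ with $x\notin P$. Their class is $\delta=\sum_j[S_{p,j}]$. The classes $\delta$ and $[S_{p,j}]$ with $j\ne0$ form a basis of the lattice of numerical classes.

Each $\mathfrak M_\alpha$ is connected. Indeed, every object degenerates to a semisimple one, and $\mathcal O_x$ degenerates to $\bigoplus_jS_{p,j}$. Any two semisimple objects of the same class are related by such exchanges and by moving points. So all the stacks $\mathrm{Fl}_{\alpha_1,\dots,\alpha_k}$ are irreducible.

Let $\mathfrak M_d(C)$ be the stack of torsion sheaves of length $d$ on $C$. Let $\pi:\mathfrak M_{d\delta}\to\mathfrak M_d(C)$ send $E$ to $F$. Let $\mathcal T_0$ be the subcategory in which all the maps $F_{p,0}\to\dots\to F_{p,w_p-1}$ are isomorphisms. It defines an open substack of $\mathfrak M_{d\delta}$ on which $\pi$ is an isomorphism.

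We map $e_\nu(f)$ to $f\in H^*(\mathfrak M_{[S_\nu]})=\mathbb Q[z]$, and $g(f)$ to $\pi^*f\in H^*(\mathfrak M_\delta)$.

### 7.2. The relations hold

Relation (R1) is Theorem B for the set of all $S_\nu$.

The torsion CoHA of $C$ is $\mathcal G(C)$. For it, $r=0$ and $\zeta=1+\Delta/u$. So (R2) follows from the next lemma, whose proof is that of Peerenboom [Pe, §4] for $C=\mathbb P^1$.

**Lemma 7.1.** *The map $\pi^*:\mathcal G(C)\to\mathcal H$ is an algebra homomorphism.*

*Proof.* Let $d=d'+d''$, and consider the proper map
$$h:\mathrm{Fl}_{d'\delta,d''\delta}\to Z:=\mathrm{Fl}_{d',d''}(C)\times_{\mathfrak M_d(C)}\mathfrak M_{d\delta}.$$
It is an isomorphism over the open locus $\mathcal T_0$.

It is also surjective. Given $F'\subset F$ of length $d'$, choose successively subsheaves $F'_j\subset F_j$ of length $d'$ that contain the image of $F'_{j-1}$ and lie in the preimage of $F'(p)\subset F_w$. This is possible because the image lies in the preimage, the image has length $\le d'$, and the preimage has length $\ge d'$.

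So $Z$ is irreducible and $h$ is birational. The refined pullback $\pi^![\mathrm{Fl}_{d',d''}(C)]$ and the class $h_*[\mathrm{Fl}_{d'\delta,d''\delta}]$ are top-degree classes on $Z$ that agree on a dense open set. Hence they are equal. The lemma follows by base change and the projection formula. ∎

*Proof of (R3).* Let $\mathcal V_j$ be the tautological bundle with fibre $H^0(F_j)$. When it has rank one, put $z_j=c_1(\mathcal V_j)$.

On $\mathfrak M_\delta$, the map $\mathcal V_j\to\mathcal V_{j+1}$ vanishes on a smooth divisor of class $\eta_j=z_{j+1}-z_j$. This divisor is isomorphic to the stack of flags with factors $S_j,S_{j-1},\dots,S_{j-w+1}$. Therefore
$$\Pi_{p,j}[\varphi]=\eta_j\,\varphi(z_0,\dots,z_{w-1}).\tag{8}$$
Since $\sum_j\eta_j=z_w-z_0=\omega$, relation (R3) follows.

*Proof of (R4).* Let $0\le j<w$ and work on $\mathfrak M_{\delta+[S_j]}$. Here $\mathcal V_j$ has rank two and $\mathcal V_{j\pm1}$ have rank one. Let $x$ be the support of $F$, with one copy of $p$ removed if $j=0$. It defines a map to $C$, through which we pull back $\gamma$.

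Subobjects isomorphic to $S_j$ are the lines in $\ker(\mathcal V_j\to\mathcal V_{j+1})$. Quotients isomorphic to $S_j$ are the rank one quotients of $\operatorname{coker}(\mathcal V_{j-1}\to\mathcal V_j)$. So each of the two flag stacks is the zero divisor of a section of a line bundle on $\mathbb P(\mathcal V_j)$. Each is irreducible and maps isomorphically to the base where $x\ne p$.

Let $y,y'$ be the Chern roots of $\mathcal V_j$, with $y$ belonging to the factor $S_j$. Put $\varphi=\gamma z_0^ky^m$, where $z_0$ means $y'$ if $j=0$. The projective bundle formula gives
$$g(\gamma z^k)\,e_j(z^m)=\sum_{y\leftrightarrow y'}\varphi\,\frac{y-z_{j-1}}{y-y'},\qquad e_j(z^m)\,g(\gamma z^k)=\sum_{y\leftrightarrow y'}\varphi\,\frac{z_{j+1}-y}{y'-y}.$$
The difference is
$$(z_{j+1}-z_{j-1})\,\frac{\varphi-\varphi|_{y\leftrightarrow y'}}{y-y'}.$$

Since $\mathrm{Fl}_{\delta,[S_j]}$ is birational over the base, this class is the Hall product of its own pullback to $\mathcal H_\delta\otimes\mathcal H_{[S_j]}$. Under this pullback, $z_{j+1}-z_{j-1}$ becomes $\eta_{j-1}+\eta_j$, and $y'$ becomes $z_j$. The divisors $\eta_i$ lie over the point $p$, so $\gamma\eta_i=\varepsilon(\gamma)\eta_i$. Now (8) gives (R4).

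### 7.3. A PBW basis

For $1\le i<w_p$, put
$$f_{p,i}(z^k)=e_{p,i-1}(1)\cdots e_{p,1}(1)\,e_{p,0}(z^k).$$
Fix a homogeneous basis of $H^*(C)$. A *standard monomial* is a product of three parts, in this order:

1. an ordered product of distinct elements $f_{p,i}(z^k)$, with $i$ weakly increasing for each $p$;
2. an ordered product of elements $g(\gamma z^k)$, with $\gamma$ in the basis and no odd factor repeated;
3. an ordered product of distinct elements $e_{p,j}(z^k)$, with $1\le j<w_p$ and $j$ weakly decreasing for each $p$.

**Proposition 7.2.** *The standard monomials form a basis of $\mathcal H$, and $\mathcal H$ is pure.*

*Let $N_p$ be the CoHA of objects supported at $p$, and put $h_k=\sum_j\Pi_{p,j}[y_0^k]\in N_p$. Then $N_p$ has the analogous basis, in which parts 1 and 3 involve only $p$, and part 2 is an ordered monomial in the $h_k$.*

*Proof.* We use a Harder–Narasimhan decomposition, as in [FR1, Theorem 6.2].

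Choose generic numbers $\theta_{p,1}>\dots>\theta_{p,w_p-1}>0$ and a number $n>\max w_p$. Define a slope $\theta/\kappa$ by
$$\theta(\delta)=0,\quad\kappa(\delta)=n,\qquad\theta(S_{p,j})=-\theta_{p,j},\quad\kappa(S_{p,j})=1\qquad(j\ne0).$$

For $1\le i<w_p$, let $U_{p,i}$ be the uniserial object with top $S_{p,0}$ and length $i$. Its slope is positive and decreases with $i$. It is stable, because its nonzero proper subobjects have negative slope.

The objects of $\mathcal T_0$ are semistable of slope $0$. This is because in any subobject, $F_{p,j}$ is at least as long as $F$.

Every uniserial object at $p$ has a filtration whose factors, starting with the subobject, are:

- at most one $U_{p,i}$;
- an object of $\mathcal T_0$;
- simples $S_{p,j}$ with $j\ne0$, in decreasing order of $j$.

The slopes decrease along this filtration. So the categories of semistable objects of fixed slope are exactly $\operatorname{add}U_{p,i}$, $\mathcal T_0$, and $\operatorname{add}S_{p,j}$ for $j\ne0$.

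Restriction to the semistable locus is multiplicative on classes of equal slope. We now describe the CoHA of each slope.

The objects $U_{p,i}$ and $S_{p,j}$ are rigid with endomorphism ring $\mathbb C$. So each gives the exterior algebra on $\mathbb Q[z]$. Its generators are the restrictions of $f_{p,i}(z^k)$ and $e_{p,j}(z^k)$ respectively.

The CoHA of $\mathcal T_0$ is $\mathcal G(C)$. It is pure, being a quotient of $T(H^*(C)[z])$. By (5) it has a basis of ordered monomials in the restrictions of the $g(\gamma z^k)$.

For objects supported at $p$, the slope $0$ CoHA is instead $\mathcal G(\{\mathcal O_p\})=\operatorname{Sym}(\mathbb Q[z])$, formed on $C$. The element $h_k$ restricts to its generator $z^k$, since only the term $j=w_p-1$ meets the semistable locus.

Finally, the flag stack of a given Harder–Narasimhan type maps properly to the stack of objects. Over the stratum of that type, it consists of the flags with semistable factors and maps bijectively. Its image meets only that stratum and strata with higher polygons.

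All strata have pure homology, so the long exact sequences of the stratification break into short exact sequences. This proves purity. It also shows that multiplying lifts in order of decreasing slope is a triangular map with isomorphisms on the diagonal. Elements belonging to different points $p$ commute, so we obtain the stated bases. ∎

### 7.4. There are no further relations

Let $\mathcal U$ be the algebra defined by (R1)–(R4). By §7.2 there is a homomorphism $\mathcal U\to\mathcal H$. By Proposition 7.2, it suffices to show that the standard monomials span $\mathcal U$.

By Theorem B, $N_p$ is presented by the relations (R1) among the $e_{p,j}$. So there are homomorphisms $N_p\to\mathcal U$, and their images for different $p$ commute. By (R3), each sends $h_k$ to $g(\omega z^k)$. By (R2) and (R4), the elements $g(\omega z^k)$ commute with each other and with all the $e_\nu(f)$.

Let $\mathcal U^0$ be the subalgebra generated by the $e_\nu(f)$ and the $g(\omega z^k)$. Using the bases of the $N_p$, we conclude that $\mathcal U^0$ is spanned by standard monomials.

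Filter $\mathcal U$ by giving $e_\nu(f)$ degree $0$ and $g(\gamma z^k)$ degree $2-\deg\gamma$. The degree $0$ part is $\mathcal U^0$. The term involving $\Delta$ in (R2) and the right side of (R4) have lower degree than the remaining terms.

So in $\operatorname{gr}\mathcal U$, the $g(\gamma z^k)$ supercommute with each other and commute with $\mathcal U^0$. Hence the standard monomials span $\operatorname{gr}\mathcal U$, and therefore they span $\mathcal U$. This proves Theorem D. ∎

## References

- [AB] M. Atiyah, R. Bott, *The Yang–Mills equations over Riemann surfaces*, Phil. Trans. Roy. Soc. London A 308 (1983).
- [BSV] T. Bozec, O. Schiffmann, E. Vasserot, *On the number of points of nilpotent quiver varieties over finite fields*, Ann. Sci. ÉNS 53 (2020).
- [De] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).
- [DFKR] V. Dotsenko, E. Feigin, P. Kucharski, M. Reineke, *Categorification of quiver diagonalization and Koszul algebras*, preprint (2024).
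- [DFR] V. Dotsenko, E. Feigin, M. Reineke, *Koszul algebras and Donaldson–Thomas invariants*, arXiv:2111.07588.
- [DM] B. Davison, S. Meinhardt, *Cohomological Donaldson–Thomas theory of a quiver with potential and quantum enveloping algebras*, Invent. Math. 221 (2020).
- [Ef] A. Efimov, *Cohomological Hall algebra of a symmetric quiver*, Compos. Math. 148 (2012).
- [FR1] H. Franzen, M. Reineke, *Semistable Chow–Hall algebras of quivers and quantized Donaldson–Thomas invariants*, Algebra Number Theory 12 (2018).
- [FR2] H. Franzen, M. Reineke, *On the cohomological Hall algebra of the Kronecker quiver*, arXiv:1904.09224.
- [Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
- [GL] W. Geigle, H. Lenzing, *A class of weighted projective curves arising in representation theory of finite dimensional algebras*, Lecture Notes in Math. 1273 (1987).
- [GR] L. Gösmann, M. Reineke, *Motives of nullcones of quiver representations*, arXiv:2502.02353.
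- [GW] W. S. Gant, B. Williams, *Spaces of generators for the $2\times2$ complex matrix algebra*, New York J. Math. 30 (2024).
- [JL] S. Jindal, W. Lim, *Cohomological Hall algebras and Quot schemes of curves*, arXiv:2609.08323.
- [KS] M. Kontsevich, Y. Soibelman, *Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson–Thomas invariants*, arXiv:1006.2706.
- [Me] S. Meinhardt, *Donaldson–Thomas invariants vs. intersection complexes for categories of homological dimension one*, preprint (2015).
- [MR] S. Mozgovoy, M. Reineke, *On the number of stable quiver representations over finite fields*, arXiv:0708.1259.
- [NT] K. Nakamoto, T. Torii, *Virtual Hodge polynomials of the moduli spaces of representations of degree 2 for free monoids*, arXiv:1501.02933.
- [Pe] T. Peerenboom, *CoHAs of torsion sheaves on weighted projective curves*, arXiv preprint (2025).
- [PS] C. Peters, J. Steenbrink, *Mixed Hodge Structures*, Springer, 2008.
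- [Re] M. Reineke, *Counting rational points of quiver moduli*, Int. Math. Res. Not. (2006).
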